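\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.3in]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Proj}{{\mathbb P}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sP}{{\mathcal P}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\Kur}{K^{\mathrm{ur}}}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Km}{Km}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Gr}{Gr}
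\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\I}{I}

\title{Elliptic surfaces isogenous to Kummer surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A K3 surface with a Shioda-Inose structure is dominated by a Kummer
surface, and hence by a product of curves. We study whether domination
by a product of curves passes to isogenous surfaces, in the case of
non-isotrivial elliptic surfaces over an elliptic curve. For each such
surface we find an integer $N$ with the following property: if a
torsor is dominated by a product of curves, then $N$ times its class
vanishes on an unramified cover of the base. For a very general curve
$C$ of genus $2$, we obtain an infinite set of deformation equivalent
torsors with $p_g=q=1$, all isogenous to the Kummer surface of $J(C)$.
At least one of them, but only finitely many, are dominated by products
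of curves.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about surfaces which carry the transcendental cohomology
of an abelian surface, and about whether this relation is always
explained by a rational map from a product of curves. We work over $\C$.

The model is the Shioda-Inose structure. Let $C$ be a curve of genus
$2$. Kumar \cite{Ku} wrote down, in terms of the Igusa-Clebsch
invariants of $C$, an elliptic K3 surface $X$ with a $2$-isogeny onto
the Kummer surface $\Km(J(C))$. The dual isogeny goes back, so there
are dominant rational maps
$$
C\times C\dashrightarrow \Km(J(C))\dashrightarrow X\dashrightarrow \Km(J(C)).
$$
Such ``sandwiches'' were found by Inose \cite{In} for singular K3
surfaces, by Shioda \cite{S2} for products of elliptic curves, and by
Ma \cite{Ma} for all Shioda-Inose structures. Paranjape \cite{Pa} and
Ingalls, Logan and Patashnick \cite{ILP} dominated further families of
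surfaces by squares of curves, and so proved cases of the algebraicity
of the Kuga-Satake correspondence.

It is natural to ask how far this goes. Morrison \cite{Mo} studied
isogenies between arbitrary surfaces of geometric genus one. Is a
surface which is isogenous to a Kummer surface always dominated by a
product of curves? There are two classical obstructions to such a
domination. Serre's \cite{Se} concerns the local geometry of a surface
inside an abelian variety. That of Deligne \cite{D1} and Schoen
\cite{Sc} concerns the cohomology of the surface, and can also be
applied to its finite \'etale covers. For K3 surfaces neither applies;
see \cite[Section 7]{Mn}.

The simplest isogenies of large degree are the maps from the torsors of
an elliptic surface to the surface itself. We treat these for elliptic
surfaces over an elliptic curve. When $p_g=1$ such surfaces are close
relatives of K3 surfaces \cite{EE}. Our main result
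(Theorem~\ref{thm:main}) bounds the order of a torsor which is
dominated by a product of curves, modulo the torsors which become
trivial on an unramified cover of the base. The bound does not depend
on the curves or on the degree of the map.

As an application (Theorem~\ref{thm:kummer}), we attach to a very
general curve $C$ of genus $2$ an elliptic surface $S$ with $p_g=q=1$
which is dominated by the square of a curve. Its locally trivial
torsors form a group $(\Q/\Z)^5$, and each of them dominates
$\Km(J(C))$. Only finitely many are dominated by products of curves,
and these have order a power of $2$. Yet all the torsors are
diffeomorphic, and corresponding finite \'etale covers have isomorphic
rational Hodge structures. Thus the obstruction is different from the
two above. We do not settle the corresponding question for K3 surfaces;
Section~\ref{sec:k3} says where the argument stops.

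The proof starts from the fact that a map from a product of curves to
an elliptic curve has separated variables, as in Berger's construction
\cite{Be}. So the cohomology of its fibers is a convolution, and the
Tannakian theory of Katz \cite{Ka} and Kr\"amer and Weissauer \cite{KW}
applies. We show that, up to translation, only finitely many local
systems on the base can contribute to a domination. This step adapts
the reasoning of Deligne and Schoen on weight one Hodge structures to
convolution groups. The interplay between Hodge theory and these groups
has been used before by Kr\"amer, Lehn and Maculan \cite{KLM}. We then
average the given map over a group of bounded order.

Section~\ref{sec:ell} collects facts on elliptic surfaces and their
torsors, and Section~\ref{sec:conv} develops what we need about
convolution. Section~\ref{sec:main} contains the main theorem and its
proof. In Section~\ref{sec:kummer} we apply it to curves of genus $2$,
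and in Section~\ref{sec:k3} we compare with other bases.

\section{Preliminaries on elliptic surfaces}\label{sec:ell}

\begin{definition}
A surface is \emph{dominated by a product of curves} if it receives a
dominant rational map from a product of smooth projective curves.
\end{definition}

Two curves always suffice. At a general point of the product, some two
coordinate directions have independent images, and we may fix the other
coordinates.

Let $B$ be an elliptic curve, with function field $K$. Let $S\to B$ be a
relatively minimal elliptic surface with a section and with non-constant
$j$-invariant, and let $E/K$ be its generic fiber. For
$\alpha\in H^1(K,E)$ let $S_\alpha\to B$ be the relatively minimal model
of the corresponding torsor, so that $S_0=S$. For a field $F\supset K$
we write $S_\alpha(F)$ for the $F$-points of its generic fiber. There
are addition maps
$$
S_\alpha(F)\times S_\beta(F)\to S_{\alpha+\beta}(F).
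$$
In particular, multiplication by the order of $\alpha$ is a dominant
rational map $S_\alpha\dashrightarrow S$.

We write $\sL$ for the complex local system formed by the first
cohomology of the smooth fibers. Translations act trivially on
cohomology, so $\sL$ is the same for all $\alpha$. It is irreducible,
because its monodromy group has finite index in $\mathrm{SL}_2(\Z)$.
Throughout, local systems live on dense Zariski open subsets of $B$,
which we shrink freely.

\begin{definition}
The \emph{Tate-Shafarevich group} $\Sha\subset H^1(K,E)$ consists of the
$\alpha$ for which $S_\alpha$ has no multiple fiber.
\end{definition}

We recall some standard facts; see \cite[Chapters I and II]{FM}. We have
$\Sha\cong(\Q/\Z)^t$, where $t$ is the rank of the transcendental
lattice $T_S$. For $\alpha\in\Sha$ the surface $S_\alpha$ is deformation
equivalent to $S$, its fundamental group is $\pi_1(B)$, and the map
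$S_\alpha\dashrightarrow S$ identifies the rational transcendental
Hodge structures. The finite \'etale covers of $S_\alpha$ are pulled
back from $B$, so the same statements hold for them.

Finally, let $\Kur$ be the union of the function fields of the finite
\'etale covers of $B$. Its Galois group over $K$ is $\widehat{\Z}^2$.

\section{Convolution on an elliptic curve}\label{sec:conv}

\subsection{Background}

An irreducible local system $\rho$ is \emph{ramified} if its monodromy
around some point of $B$ is non-trivial. Otherwise it has rank one,
since $\pi_1(B)$ is abelian. In particular $\sL$ is ramified. We put
$P_\rho=j_*\rho[1]$, where $j$ is the inclusion of the open set on which
$\rho$ is defined. We write $\delta_a$ for the skyscraper sheaf at
$a\in B$.

Let $\sP$ be the category of finite direct sums of the $\delta_a$ and of
the $P_\rho$, with $\rho$ ramified and of geometric origin. An object is
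\emph{punctual} if it is a sum of skyscrapers. The convolution $P*Q$ is
the derived direct image of $P\boxtimes Q$ under the group law of $B$.
Thus $\delta_a*P$ is the translate of $P$ by $a$.

\begin{theorem}[\cite{Ka}, \cite{KW}]
Convolution makes $\sP$ a semisimple neutral Tannakian category. Its
unit is $\delta_0$, the dual $P^\vee$ is the pullback by $-1$ of the
Verdier dual, and $\omega(P)=H^0(B,P)$ is a fiber functor.
\end{theorem}

No generic twist is needed in the fiber functor here, because
$H^i(B,P\otimes\chi)=0$ for $i\neq0$, for all $P$ in $\sP$ and all rank
one local systems $\chi$ on $B$.

Write $\dim P=\dim\omega(P)$, and let $\rk P$ be the generic rank. Then
$P$ is punctual exactly when $\rk P=0$. Since $B$ has Euler
characteristic zero, $\dim P_\rho$ is the sum of the codimensions of the
local monodromy invariants of $\rho$. The same formula, applied to a
general stalk of a convolution, gives
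\begin{equation}\label{eq:rank}
\rk(P*Q)=\rk P\cdot\dim Q+\dim P\cdot\rk Q.
\end{equation}

For $R$ in $\sP$, let $G(R)\subset\mathrm{GL}(\omega(R))$ be the
reductive group whose representations form the Tannakian subcategory
$\langle R\rangle$ generated by $R$. Let $\g(R)$ be the derived algebra
of its Lie algebra. Direct image by multiplication by $n$ is a tensor
functor $[n]_*\colon\sP\to\sP$ which commutes with $\omega$. So
$G([n]_*R)$ is a subgroup of $G(R)$. If $P$ has no punctual summand,
neither has $[n]_*P$.

The next lemma is a special case of results of Weissauer \cite{We} and
of \cite{KW}. In dimension one it has a short proof.

\begin{lemma}\label{lem:punctual}
Let $R$ be an object of $\sP$, and put $G=G(R)$ and $\g=\g(R)$.
\begin{enumerate}
\item For some $n\ge1$, the group $G([n]_*R)$ lies in the identity
component $G^\circ$.
\item An object $P$ of $\langle R\rangle$ is punctual if and only if
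$\g$ acts trivially on $\omega(P)$.
\item Let $P$ and $Q$ be simple objects of $\langle R\rangle$. If the
$\g$-modules $\omega(P)$ and $\omega(Q)$ have a common constituent, then
$Q$ is a translate of $P$. If $\omega(P)$ is reducible under $\g$, then
$\delta_a*P\cong P$ for some $a\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that $G$ acts on $\omega(P)$ through a finite group. Only
finitely many simple objects occur in the powers $P^{*m}$, so
$\rk P^{*m}\le c\,(\dim P)^m$ for a constant $c$. By \eqref{eq:rank},
$\rk P^{*m}=m\rk P\,(\dim P)^{m-1}$. Hence $P$ is punctual. So the
irreducible representations of $G/G^\circ$ are finitely many
$\delta_a$, and the points $a$ are torsion. If $n$ kills them all, then
$G([n]_*R)$ has trivial image in $G/G^\circ$.

(2) A punctual object is a sum of objects of dimension one, so $\g$ acts
trivially on it. Conversely, if $\g$ acts trivially, then $\omega(P)$ is
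a sum of characters of $G^\circ$. By (1), $[n]_*P$ is a sum of objects
$Q$ of dimension one. For each of them $Q*Q^\vee=\delta_0$, so
$\rk Q=0$ by \eqref{eq:rank}. Hence $P$ is punctual.

(3) The space $\Hom_\g(\omega(P),\omega(Q))$ is $G$-stable. By (2) it
corresponds to a punctual summand of $P^\vee*Q$. Each $\delta_a$ in this
summand gives an isomorphism $\delta_a*P\cong Q$. If $Q=P$, then
$\delta_0$ occurs exactly once, which proves the last assertion.
\end{proof}

\subsection{Hodge theory}

\begin{lemma}\label{lem:hodge}
Let $\rho$ be a ramified irreducible local system with quasi-unipotent
local monodromy, which underlies a polarizable complex variation of
Hodge structure. Then at least two Hodge types occur in
$H^1(B,j_*\rho)$.
\end{lemma}

\begin{proof}
Let $p$ and $p'$ be the least and greatest indices for which $\Gr_F$ of
the variation is non-zero. Let $\mathcal V$ be the Deligne extension
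whose residues have eigenvalues in $[0,1)$, and put
$\mathcal Q=\Gr_F^p\mathcal V$. By Zucker's theory \cite{Zu} (see also
\cite{DS}),
$$
\Gr_F^pH^i(B,j_*\rho)=H^i(B,\mathcal Q).
$$
The left side vanishes for $i=0$. By Riemann-Roch it has dimension
$-\deg\mathcal Q$ for $i=1$.

Now $\deg\mathcal Q$ equals the integral of the Chern form of the Hodge
metric, minus the sum of the eigenvalues of the residues on $\mathcal Q$
\cite{Pe}. These eigenvalues are non-negative. By Griffiths' curvature
formula the integral is at most $0$, with equality only if $F^{p+1}$ is
flat. Suppose that $\deg\mathcal Q=0$. Then $F^{p+1}=0$ by
irreducibility, so $\rho$ is unitary and $\mathcal Q=\mathcal V$.
Moreover all the eigenvalues vanish. The local monodromies are then
unitary and unipotent, hence trivial, which is a contradiction.

So $\Gr_F^pH^1\neq0$. Applying this to the dual variation and using
Poincar\'e duality, we get $\Gr_F^{p'+1}H^1\neq0$.
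\end{proof}

Let $Y\to B$ be a finite map from a smooth projective curve, not
necessarily connected. Let $R_Y$ be the sum of the ramified summands of
the direct image of $\C_Y[1]$. It underlies a polarizable Hodge module,
and $\omega(R_Y)$ is a Hodge substructure of $H^1(Y,\C)$. Let $d$ be the
endomorphism of $\omega(R_Y)$ which is $1$ on classes of type $(1,0)$
and $0$ on classes of type $(0,1)$.

\begin{proposition}\label{prop:fund}
Put $R=R_Y$ and $\g=\g(R)$. There is an element $h\in\g$ such that $d-h$
commutes with $\g$, and $h$ has a non-zero component in every simple
factor of $\g$. Every irreducible $\g$-submodule of $\omega(R)$ is a
fundamental representation of a single simple factor, and $h$ has
exactly two eigenvalues on it.
\end{proposition}

\begin{proof}
By Saito's theory \cite{Sa}, each $R^{*a}*(R^\vee)^{*b}$ underlies a
polarizable Hodge module, compatibly with the K\"unneth isomorphism and
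duality. Its summand supported at $0$ is a Hodge submodule. The image of
that summand under $\omega$ is the space of $G(R)$-invariant tensors of
type $(a,b)$. So these spaces are preserved by the one-parameter group
generated by $d$. A reductive group is the pointwise stabilizer of its
invariant tensors, and therefore this one-parameter group normalizes
$G(R)$. Thus $\mathrm{ad}\,d$ is a derivation of $\g$, and it equals
$\mathrm{ad}\,h$ for a unique $h\in\g$. Note that $\mathrm{ad}\,h$ is
diagonalizable with integer eigenvalues.

Suppose that $h$ has component $0$ in a simple factor $\mathfrak a$.
Then $\mathfrak a$ commutes with $d$, so it lies in a single Hodge
component of $\End\omega(R)=\omega(R*R^\vee)$. The $G(R)$-stable
subspace $\g$ is $\omega(P)$ for a summand $P$ of $R*R^\vee$. By
Lemma~\ref{lem:punctual}(2), $P$ has no punctual summand. Choose $n$ as
in Lemma~\ref{lem:punctual}(1). The subspace $\mathfrak a$ is stable
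under $G([n]_*R)$, so it contains $\omega(P_\rho)$ for a simple
non-punctual summand $P_\rho$ of $[n]_*P$.

By \cite[Proposition 1.13]{D2}, $\rho$ underlies a polarizable complex
variation of Hodge structure, and the $\rho$-isotypic part of
$[n]_*(R*R^\vee)$ is $P_\rho\otimes H$ for a complex Hodge structure
$H$. Our copy of $\omega(P_\rho)$ is $\omega(P_\rho)\otimes w$ for some
non-zero $w\in H$. It lies in a single Hodge component of
$\omega(P_\rho)\otimes H$, so $\omega(P_\rho)$ has a single Hodge type.
This contradicts Lemma~\ref{lem:hodge}.

Now let $W\subset\omega(R)$ be an irreducible $\g$-module. It is
non-trivial by Lemma~\ref{lem:punctual}(2). On its isotypic component
$W\otimes W'$ we have $d=h\otimes1+1\otimes z$ for some $z\in\End W'$.
So the eigenvalues of $h$ on $W$ lie in a set $\{c,c+1\}$. Call the
difference between the greatest and least eigenvalues of $h$ on a module
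its width. Choose a Cartan subalgebra and a chamber so that $h$ is
dominant. The width of the module of highest weight $\lambda$ is then
$(\lambda-w_0\lambda)(h)$, where $w_0$ is the longest element of the
Weyl group. This is additive in $\lambda$. It is a positive integer for
every fundamental weight of every simple factor, since no component of
$h$ vanishes. The width of $W$ is at most $1$, so its highest weight is
fundamental.
\end{proof}

\section{Torsors dominated by products of curves}\label{sec:main}

\subsection{Separation of variables}

\begin{lemma}\label{lem:sep}
Let $f\colon D_1\times D_2\dashrightarrow S_\alpha$ be dominant. Then
the induced map to $B$ has the form
$$
\sigma(x_1,x_2)=\varphi_1(x_1)+\varphi_2(x_2)
$$
with both $\varphi_i\colon D_i\to B$ non-constant. Moreover
$\alpha\in\Sha$, and the algebraic closure $K'$ of $K$ in
$\C(D_1\times D_2)$ is unramified over $K$.
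\end{lemma}

\begin{proof}
A rational map from a smooth variety to $B$ is a morphism, and its form
is given by the rigidity lemma. Suppose that $\varphi_2$ is constant.
Then $D_2$ maps onto the general fiber of $S_\alpha$, so these fibers
lie in finitely many isogeny classes. This is impossible, since $j$ is
non-constant. The same holds for $\varphi_1$.

It follows that $d\sigma$ vanishes at only finitely many points. So
every component of every fiber of $\sigma$ has multiplicity one. Hence
the Stein factorization of $\sigma$ is unramified over $B$. Since $f$ is
defined at the generic point of each such component, $S_\alpha$ has no
multiple fiber.
\end{proof}

\subsection{Main theorem}

\begin{theorem}\label{thm:main}
Let $S\to B$ be an elliptic surface with a section and non-constant
$j$-invariant over an elliptic curve. There is an integer $N\ge1$ with
the following property. If $S_\alpha$ is dominated by a product of
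curves, then $\alpha\in\Sha$, and $N\alpha$ becomes trivial over $\Kur$.

If $E(\Kur)$ is finitely generated, then only finitely many of the
$S_\alpha$ are dominated by products of curves.
\end{theorem}

\begin{remark}
Taking a trace shows at once that $\deg\varphi_1$ kills $\alpha$. But
this degree can be made divisible by any integer, by passing to a cover
of $D_1$. The content of the theorem is that such covers help only by a
bounded factor, apart from their effect on the base.
\end{remark}

\subsection{Convolution factors}

\begin{definition}
A \emph{factor} of $\sL$ is a ramified irreducible local system $\rho$
with finite monodromy such that $P_\sL$ is a summand of
$P_\rho*P_{\rho'}$, for some ramified irreducible $\rho'$ with finite
monodromy.
\end{definition}

\begin{proposition}\label{prop:factors}
Let $r$ be the rank of the semisimple Lie algebra $\g(P_\sL)$. Up to
translation, $\sL$ has at most $r$ factors.
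\end{proposition}

\begin{proof}
Take any $r+1$ factors $\rho$, with their companions $\rho'$. Choose
$Y\to B$ so that all of these occur in $R=R_Y$, and put $\g=\g(R)$.
Since $P_\sL$ lies in $\langle R\rangle$, the algebra $\g(P_\sL)$ is the
sum of the simple factors of $\g$ which act non-trivially on
$\omega(P_\sL)$. We claim:
\begin{equation}\label{eq:claim}
\text{$\omega(P_\rho)$ contains a fundamental representation of a simple
factor of $\g(P_\sL)$.}
\end{equation}

Let $V$ be an irreducible $\g$-submodule of $\omega(P_\sL)$. It is
non-trivial by Lemma~\ref{lem:punctual}(2). It embeds in $W\otimes W'$
for some irreducible $\g$-submodules $W\subset\omega(P_\rho)$ and
$W'\subset\omega(P_{\rho'})$. By Proposition~\ref{prop:fund} these are
fundamental representations of simple factors $\mathfrak s$ and
$\mathfrak s'$. If $\mathfrak s\ne\mathfrak s'$, then $V\cong W\otimes
W'$. If $\mathfrak s=\mathfrak s'$, then $V$ is a non-trivial
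representation of $\mathfrak s$. In both cases $\mathfrak s$ acts
non-trivially on $V$, which proves \eqref{eq:claim}.

There are only $r$ such fundamental representations. So two of our
$r+1$ factors have a constituent in common, and by
Lemma~\ref{lem:punctual}(3) they are translates of each other.
\end{proof}

Arbitrarily many translates of a factor may occur in one cover of $B$,
so the Galois groups which we must handle are not of bounded order. The
next lemma deals with this.

\begin{lemma}\label{lem:group}
There is an integer $N\geq1$, depending only on $\sL$, with the following
property. Let $\Sigma\subset B$ be finite. Let $\Lambda$ be a
representation of $\pi_1(B\smallsetminus\Sigma)$ which is a finite
direct sum of factors of $\sL$, or of their duals. Then the image of
$\pi_1(B\smallsetminus\Sigma)$ in $\mathrm{GL}(\Lambda)$ has a subgroup
$H$ of order dividing $N$ with $\Lambda^H=0$. Every prime divisor of $N$
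divides the order of the monodromy group of some factor.
\end{lemma}

\begin{proof}
Choose representatives $\rho_1,\dots,\rho_k$ for the factors up to
translation. Let $G_i$ be the monodromy group of $\rho_i$, and
$\Sigma_i$ its set of ramification points. Let $\Delta\subset B$ be the
set of non-zero differences of two points of the same $\Sigma_i$, and
put $m=|\Delta|+1$. Let $\Phi$ be the quotient of the free group on
$m+2$ letters by the intersection of the kernels of all its
homomorphisms to the $G_i$. It is a subgroup of a finite product of
copies of the $G_i$. We put $N=|\Phi|$.

Color the points of $\Sigma$ one at a time with $m$ colors, so that two
points whose difference lies in $\Delta$ never have the same color. The
group $\pi_1(B\smallsetminus\Sigma)$ is generated by two elements $x,y$
and loops $\gamma_p$ around the points $p\in\Sigma$. Let $u_c$ be the
product, in any order, of the $\gamma_p$ with $p$ of color $c$. Let $H$
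be the subgroup of $\mathrm{GL}(\Lambda)$ generated by the images of
$x,y,u_1,\dots,u_m$. It is a quotient of $\Phi$, so its order divides
$N$.

Let $\rho$ be an irreducible summand of $\Lambda$. Its ramification
points form a translate of some $\Sigma_i$, so they have distinct
colors. The loops around the other points act trivially on $\rho$. So
if $\rho$ is ramified at a point $p$ of color $c$, then $u_c$ and
$\gamma_p$ act on $\rho$ in the same way. Hence $H$ maps onto the
monodromy group of $\rho$, and it fixes no non-zero vector of $\rho$.
\end{proof}

\subsection{Completion of proof}

Let $f\colon D_1\times D_2\dashrightarrow S_\alpha$ be dominant. We use
the notation of Lemma~\ref{lem:sep}. Passing to Galois closures, we may
assume that both $\varphi_i$ are Galois covers. Let $G$ be the group of
$\varphi_1$. It acts on $D_1\times D_2$ and preserves $\sigma$. Put
$F=\C(D_1\times D_2)$ and
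$$
\Lambda=\Hom(\sL,R^1\sigma_*\C),
$$
the space of homomorphisms of local systems over a small open subset of
$B$.

A point $Q\in S_\beta(F)$ is a rational map
$D_1\times D_2\dashrightarrow S_\beta$ over $B$. Pullback on the first
cohomology of the general fiber gives an element $[Q]\in\Lambda$. We have
$[Q+Q']=[Q]+[Q']$, and $[Q\circ g]=g^*[Q]$ for $g\in G$. Moreover
$[Q]=0$ if and only if $Q$ is constant on each connected component of
the general fiber of $\sigma$, that is, if and only if
$Q\in S_\beta(K')$.

We now decompose $\Lambda$. Write
$\varphi_{1*}\C[1]=\bigoplus_\rho W_\rho\otimes P_\rho$, where $\rho$
runs over the irreducible local systems which become trivial on $D_1$.
Here $W_\rho$ is an irreducible representation of $G$, namely the
monodromy representation of $\rho$ or its dual, according to
conventions. Decompose $\varphi_{2*}\C[1]$ in the same way. Then
$$
R\sigma_*\C[2]=\bigoplus_{\rho,\rho'}W_\rho\otimes W_{\rho'}\otimes
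(P_\rho*P_{\rho'}).
$$
If $\rho$ is unramified, then
$P_\rho*P_{\rho'}=P_\rho\otimes R\Gamma(B,P_{\rho'}\otimes\rho^{-1})$.
Its cohomology sheaves are sums of copies of the rank one system $\rho$,
and they receive no map from $\sL$. The same holds if $\rho'$ is
unramified. If both are ramified, then $P_\rho*P_{\rho'}$ is a
semisimple perverse sheaf, and it contributes to $\Lambda$ only when
$P_\sL$ is a summand. So the only $W_\rho$ which occur in $\Lambda$ are
those for which $\rho$ is a factor of $\sL$.

Therefore Lemma~\ref{lem:group} applies to $\Lambda$. Let $H$ be the
subgroup which it provides, and lift its elements to
$g_1,\dots,g_e\in G$, where $e=|H|$. Put
$$
Q=f\circ g_1+\dots+f\circ g_e\in S_{e\alpha}(F).
$$
Then $[Q]$ is fixed by $H$, so $[Q]=0$. Hence $Q\in S_{e\alpha}(K')$.
Since $e$ divides $N$ and $K'\subset\Kur$, the class $N\alpha$ becomes
trivial over $\Kur$. Together with Lemma~\ref{lem:sep}, this proves the
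first assertion.

Suppose that $M=E(\Kur)$ is finitely generated. The classes which become
trivial over $\Kur$ form the group $H^1(\Pi,M)$, where
$\Pi=\Gal(\Kur/K)$. Let $\Pi_0\cong\widehat\Z^2$ be the open subgroup
which acts trivially on $M$. There is an exact sequence
\begin{equation}\label{eq:infres}
0\to H^1(\Pi/\Pi_0,M)\to H^1(\Pi,M)\to\Hom(\Pi_0,M_{\mathrm{tors}}),
\end{equation}
so $H^1(\Pi,M)$ is finite. The $N$-torsion of $\Sha$ is finite too. This
leaves finitely many possibilities for $\alpha$, and proves
Theorem~\ref{thm:main}. \qed

\section{An application to curves of genus \texorpdfstring{$2$}{2}}
\label{sec:kummer}

\subsection{An elliptic surface over a Kummer surface}

Let $\pi\colon\Gamma\to B$ be a double cover branched at four points
$p_1,\dots,p_4$, with involution $\iota$. Thus $\Gamma$ has genus $3$,
and $K_\Gamma=\pi^*\mathcal M$ for a line bundle $\mathcal M$ with
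$\mathcal M^2=\sO(\sum p_i)$. Let $\eta$ be the rank one local system of
the cover. The Prym variety $A$ is an abelian surface with a
polarization of type $(1,2)$. Such covers have four moduli, and their
Prym varieties fill out a dense subset of the moduli space of
$(1,2)$-polarized abelian surfaces \cite{Ba}. From now on $\Gamma$ is
very general.

Consider the surface $\Sym^2\Gamma/\iota$; quotients of this kind appear
in \cite{Pa} and \cite{ILP}. It is a double cover of the ruled surface
$\Sym^2B\to B$, branched along the four sections
$\{p_i+x: x\in B\}$. Any two of these meet once, transversally. The six
intersection points lie over the six distinct points $p_i+p_j$ of $B$.
So the minimal resolution $S$ of $\Sym^2\Gamma/\iota$ is an elliptic
surface over $B$ with full $2$-torsion. Its singular fibers are six
fibers of type $\I_2$. In particular $j$ is non-constant, and
$p_g=q=1$.

By construction $\Gamma\times\Gamma$ dominates $S$. The map
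$(x,y)\mapsto(x-\iota x)+(y-\iota y)$ onto $A$ descends to a dominant
rational map $S\dashrightarrow\Km(A)$. The $\iota$-invariant part of
$\bigwedge^2H^1(\Gamma)$ is $\bigwedge^2H^1(B)\oplus\bigwedge^2H^1(A)$.
So this map identifies the rational transcendental Hodge structures,
which have rank $5$.

\begin{lemma}\label{lem:eta}
Every factor of $\sL$ is a translate of $\eta$ or of $[-1]^*\eta$.
\end{lemma}

\begin{proof}
The map $\Gamma\times\Gamma\dashrightarrow S$ gives a non-zero element
of the space $\Lambda$ of Section~\ref{sec:main}. So $P_\sL$ is a summand
of $P_\eta*P_\eta$. Let $\rho$ be a factor, with companion $\rho'$.
Choose $Y$ so that $\Gamma$ is one of its components and $\rho,\rho'$
occur in $R_Y$, and put $\g=\g(R_Y)$.

No non-zero translation preserves $\{p_1,\dots,p_4\}$. By
Lemma~\ref{lem:punctual}(3), the four-dimensional $\g$-module
$\omega(P_\eta)=H^1(A,\C)$ is irreducible. By
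Proposition~\ref{prop:fund} it is a standard representation of a simple
factor $\mathfrak s$ isomorphic to $\mathfrak{sl}_4$ or
$\mathfrak{sp}_4$. The endomorphism $d-h$ is a scalar on it, so $h$ has
two eigenvalues of multiplicity two there. Thus $h$ has three
eigenvalues on the second fundamental representation of $\mathfrak s$.

No other simple factor acts on $\omega(P_\sL)$. By \eqref{eq:claim} and
Proposition~\ref{prop:fund}, $\omega(P_\rho)$ contains $\omega(P_\eta)$
or its dual. We conclude by Lemma~\ref{lem:punctual}(3).
\end{proof}

\subsection{Sections over unramified covers}

\begin{lemma}\label{lem:tower}
The group $M=E(\Kur)$ is finitely generated, and $H^1(\Pi,M)$ is a finite
$2$-group.
\end{lemma}

\begin{proof}
We first show that a character $\chi$ of $\Pi$ with $\chi^2\ne1$ does
not occur in $M\otimes\C$. Let $B'\to B$ be a finite \'etale cover, and
put $V=\Sym^2\Gamma\times_BB'$. The Mordell-Weil group of $S\times_BB'$,
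tensored with $\Q$, embeds equivariantly in the N\'eron-Severi space as
the orthogonal complement of the zero section and the fiber components
\cite{S1}. These classes come from $V/\iota$, so they pull back
injectively to $V$. It is therefore enough to show that $\NS(V)\otimes\C$
meets the summand
$$
\textstyle\bigwedge^2H^1(\Gamma,\pi^*\chi)\subset H^2(V,\C)
$$
trivially, for every such $\chi$ which factors through $\Gal(B'/B)$.

Write $H^1(\Gamma,\pi^*\chi)=H^{1,0}\oplus H^{0,1}$. Then
$H^{1,0}=H^0(B,\mathcal M\otimes\chi)$, and $H^{0,1}$ is dual to
$H^0(B,\mathcal M\otimes\chi^{-1})$. Both have dimension two. A first
order deformation $\xi$ of $(\Gamma,\iota)$ gives a Kodaira-Spencer map
$\theta_\xi\in\Hom(H^{1,0},H^{0,1})$. The transpose of
$\xi\mapsto\theta_\xi$ is the multiplication
$$
H^0(B,\mathcal M\otimes\chi)\otimes H^0(B,\mathcal M\otimes\chi^{-1})\to
H^0(B,\mathcal M^2)=H^0(\Gamma,K_\Gamma^2)^\iota .
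$$
By the base point free pencil trick, its kernel is $H^0(B,\chi^{-2})=0$.
So every element of $\Hom(H^{1,0},H^{0,1})$ is a $\theta_\xi$.

Since $\Gamma$ is very general, the classes in $\NS(V)$ remain of type
$(1,1)$ under all small deformations, for each of the countably many
$B'$. So an element $\sum a_i\wedge b_i$ of our intersection, with
$a_i\in H^{1,0}$ and $b_i\in H^{0,1}$, satisfies
$\sum\theta_\xi(a_i)\wedge b_i=0$ for all $\xi$. The resulting pairing
between $\Hom(H^{1,0},H^{0,1})$ and $H^{1,0}\otimes H^{0,1}$, with values
in the line $\bigwedge^2H^{0,1}$, is perfect. So the element is zero.

All singular fibers of $S\times_BB'$ have type $\I_2$, and torsion
sections inject into the product of the component groups \cite{S1}.
Hence $M_{\mathrm{tors}}=E[2]$, which is defined over $K$. Let $K_2$ be
the fixed field of $2\Pi$. By the first part, $gQ-Q$ is torsion for all
$Q\in M$ and $g\in2\Pi$. So $2M\subset E(K_2)$, and $M$ is finitely
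generated. It also follows that $4\Pi$ acts trivially on $M$. Both outer
terms in \eqref{eq:infres} are therefore finite $2$-groups.
\end{proof}

\subsection{Failure of the sandwich}

\begin{theorem}\label{thm:kummer}
Let $C$ be a very general curve of genus $2$, and let $X$ be the K3
surface with Shioda-Inose structure attached to it in \cite{Ku}. There
is an elliptic surface $S$ with $p_g=q=1$ and $\Sha\cong(\Q/\Z)^5$ such
that the following hold.
\begin{enumerate}
\item For every $\alpha\in\Sha$ there are dominant rational maps
$$
S_\alpha\dashrightarrow S\dashrightarrow\Km(J(C))\dashrightarrow X,
$$
and they identify the rational transcendental Hodge structures.
\item The surface $S$ is dominated by the square of a curve of genus $3$.
\item Only finitely many $S_\alpha$ are dominated by products of curves,
and for these the order of $\alpha$ is a power of $2$.
\end{enumerate}
\end{theorem}

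\begin{proof}
The Jacobian $J(C)$ is $2$-isogenous to a very general
$(1,2)$-polarized abelian surface $A$. The Prym map is dominant, so we
may choose $\Gamma$ with Prym variety $A$ outside any given countable
union of proper subvarieties of its moduli space. Let $S$ be the surface
constructed above. The isogeny gives a dominant map
$\Km(A)\dashrightarrow\Km(J(C))$, and the dual of Kumar's $2$-isogeny
gives the map to $X$. This proves (1) and (2).

Finiteness in (3) follows from Theorem~\ref{thm:main} and
Lemma~\ref{lem:tower}. By Lemmas~\ref{lem:eta} and \ref{lem:group}, we
may take $N$ to be a power of $2$. The class $N\alpha$ lies in the
$2$-group $H^1(\Pi,M)$, which gives the last assertion.
\end{proof}

\begin{remark}
Let $\alpha\in\Sha$ have odd order greater than $1$. Then $S_\alpha$ is
dominated by no abelian surface, no Kummer surface and no product of
curves. On the other hand it is diffeomorphic to $S$. Each of its finite
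\'etale covers has the rational Hodge structure of a cover of $S$, and
that cover is dominated by a product of \'etale covers of $\Gamma$. So
no argument with these Hodge structures alone could prove
Theorem~\ref{thm:kummer}.
\end{remark}

\section{Comparison with other bases}\label{sec:k3}

If the base has genus at least $2$, any map to it from $D_1\times D_2$
factors through one of the projections. The first step of
Lemma~\ref{lem:sep} then shows that no non-isotrivial elliptic surface
over that base is dominated by a product of curves. So elliptic bases
are the only irrational ones over which the question arises.

For an elliptic K3 surface the base is $\Proj^1$, and a rational function
on $D_1\times D_2$ need not have separated variables. There is then no
convolution to study. Theorem~\ref{thm:main} applies to the pullback of
a non-isotrivial fibration by any cover of $\Proj^1$ of genus one, but it
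says nothing about the K3 surface itself. We leave open whether every K3
surface which dominates $\Km(J(C))$ is dominated by a product of curves.
Theorem~\ref{thm:kummer} shows that a positive answer cannot follow from
a general principle about torsors of elliptic surfaces.

\end{document}
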